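# Anomalous scaling in the Kraichnan model and the threshold for saturation of intermittency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary passive scalar of the incompressible Kraichnan model is intermittent. In every dimension $d\ge2$, for every roughness exponent $\xi\in(0,2)$ and every order $p>2$, the structure function exponents satisfy $\zeta_p<p\zeta_2/2$. We also determine their growth for large $p$. They stay bounded if and only if $\xi>1$, and $\zeta_p=(\log p)^{1-\xi+o(1)}$ for $\xi\le1$. In particular, for $\xi\le1$ the scalar is Hölder continuous at zero diffusivity.

## 1. Introduction

### 1.1 The model

Fix $d\ge2$ and $\xi\in(0,2)$, and put $\gamma=2-\xi$. The Kraichnan model is
$$d\theta+\circ\, dW\cdot\nabla\theta=\kappa\Delta\theta\,dt+dF\qquad\text{on }\mathbb R^d.\tag{1}$$
Here $W$ and $F$ are independent centered Gaussian fields, Brownian in time, with spatial covariances $Q(x-y)$ and $\chi(x-y)$. We take
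$$Q(z)=\int e^{ik\cdot z}\,\mathcal E(k)\Big(I-\frac{k\otimes k}{|k|^2}\Big)dk,\qquad \mathcal E(k)=(1+|k|^2)^{-\frac{d+\xi}2}(1+\eta^2|k|^2)^{-4}.$$
The function $\chi$ is radial, positive definite and Schwartz, with $\chi(0)=1$. If $d=2$ we also assume $\int\chi=0$, so that the stationary variance is finite.

We take $0<\kappa\le1$ and $0<\eta\le\ell_*:=\kappa^{1/\xi}$. The cutoff $\eta$ only serves to make (1) classical. All estimates are uniform in $\eta$ and $\kappa$.

The structure functions of the stationary solution are
$$S_p(r)=\mathbb E|\theta(x)-\theta(y)|^p,\qquad |x-y|=r.$$
A statement holds *in the inertial range* if it holds for $R\ell_*\le r\le1/R$, with $R$ independent of $\kappa$ and $\eta$. The constant $R$ may depend on $p$ and on other fixed parameters. Constants $c,C>0$ depend only on $d,\xi,\chi$ unless indicated otherwise.

### 1.2 Previous results

Kraichnan [15] found that $S_2(r)\asymp r^\gamma$. He later conjectured [16] *anomalous scaling*: $S_p(r)\approx r^{\zeta_p}$ with $\zeta_p<p\gamma/2$ for $p>2$. Formal expansions support this for $\xi\to0$ [2, 11], for $d\to\infty$ [6] and for $\xi\to2$ [21], as do simulations [9, 19].

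Chertkov [5] predicted by an instanton calculation that $\zeta_p$ *saturates*, meaning that it stays bounded, when $\xi>1$. His instanton is unstable for $\xi<1$, and he left that case open. Balkovsky and Lebedev [1] predicted saturation in high dimension. Celani, Lanotte, Mazzino and Vergassola [4] observed it numerically for $\xi$ near 2, and expected it for smaller $\xi$ at higher orders.

The rigorous theory includes the construction of the rough flow by Le Jan and Raimond [18], Hakulinen's bounds on stationary correlation functions [12], and anomalous dissipation [20]. Galeati, Grotto and Maurelli [10] and Drivas, Galeati and Pappalettera [8] proved anomalous regularization, with sharp second-moment estimates.

Huang and Khoshnevisan [14] studied a shear version of (1). For a spatially constant velocity they proved multifractality of the decay in time, which they present as a preliminary version of the intermittency predicted in turbulence. Intermittency has also been proved for a specially designed deterministic velocity [13].

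To our knowledge, anomalous scaling for (1) had not been proved for any $d$, $\xi$ or $p$.

### 1.3 Results

**Theorem 1 (anomalous scaling).** There is $\beta>0$ such that, for every $p>2$, in the inertial range,
$$\frac{S_p(r)}{S_2(r)^{p/2}}\ \ge\ c_p\,r^{-\beta(p-2)}.$$

**Theorem 2 (saturation threshold).** The following bounds hold in the inertial range.

(a) If $\xi>1$, then $S_p(r)\ge c^p\,r^{C}$ for all $p\ge2$.

(b) If $\xi<1$, then for all large $p$,
$$c_p\,r^{C(\log p)^{1-\xi}(\log\log p)^7}\le S_p(r)\le C_p\,r^{c(\log p)^{1-\xi}}.$$

(c) If $\xi=1$, there is a function $\omega(p)\to\infty$ such that for all large $p$,
$$c_p\,r^{C(\log\log p)^7}\le S_p(r)\le C_p\,r^{\omega(p)}.$$

All moments of $\theta(x)$ are bounded uniformly in $\kappa$ and $\eta$, and $S_2(r)\le Cr^\gamma$. So the finite-dimensional distributions have subsequential limits as $\kappa\to0$, and every limit field inherits these bounds for all small $r$.

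For a limit field, let $\zeta_p$ be any limit point of $\log S_p(r)/\log r$ as $r\to0$. Theorem 1 gives $\zeta_p\le p\zeta_2/2-\beta(p-2)$. Theorem 2 says that **the exponents saturate if and only if $\xi>1$**. Kolmogorov's continuity criterion also gives the following.

**Corollary 3.** If $\xi\le1$, every limit field has a locally Hölder continuous version.

We do not prove that $\log S_p(r)/\log r$ converges, and we do not compute individual exponents.

The proof of Theorem 1 makes precise Landau's objection to Kolmogorov's 1941 theory, that large eddies modulate small increments. We show that each range of scales contributes a fixed amount of entropy to a positive martingale. The lower bounds in Theorem 2 implement Chertkov's picture of two separating drops [5], using a change of measure and chaining. The upper bounds come from steering particles towards each other.

## 2. Preliminaries

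### 2.1 Particles

A *particle* is a solution of $dX=W(dt,X)+\sqrt{2\kappa}\,dB$. Different particles share $W$ and have independent standard Brownian motions $B$. Since $Q\in C_b^8$ is divergence free, this equation generates a flow of diffeomorphisms whose inverse is a flow with the same law [17, Ch. 4].

Let $K_{s,t}(x)$ be the conditional law, given $W$, of the position at time $t$ of a particle that is at $x$ at time $s$. These kernels satisfy the Chapman–Kolmogorov equation, and $K_{s,t}$ depends only on the increments of $W$ in $[s,t]$. For a finite signed measure $\nu$ and an even function $f$, write
$$\nu_t=\int K_{0,t}(x)\,\nu(dx),\qquad f[\nu]=\iint f(x-y)\,\nu(dx)\nu(dy).$$
The total variation norm $\|\nu_t\|_{TV}$ is nonincreasing in $t$.

Solving (1) along backward characteristics and reversing time represents the stationary solution at a fixed time as
$$\theta(x)=\int_0^\infty\langle F(dt),K_{0,t}(x)\rangle .$$
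Convergence is verified in Lemma 5. Given $W$, the variable $\langle\theta,\nu\rangle$ is centered Gaussian with variance
$$V[\nu]=\int_0^\infty\chi[\nu_t]\,dt .$$
The field $\theta$ is homogeneous and isotropic. From now on $t$ denotes the reversed time, and $\mathcal F_t$ is the filtration of $W$.

The separation $Z$ of two particles is a diffusion with generator
$$\mathcal L=a:\nabla^2=\nabla\cdot(a\nabla),\qquad a=D+2\kappa I,\qquad D(z)=Q(0)-Q(z).$$
We have
$$D(z)\le C\min(|z|,1)^\xi I,\qquad a(z)\asymp\min(|z|+\ell_*,1)^\xi I.\tag{2}$$
The upper bounds follow from $1-\cos(k\cdot z)\le\min(2,|k|^2|z|^2)$. For the lower bound, when $|z|\ge\eta$ keep in $D$ only the frequencies with $1\le|k|\min(|z|,1)\le2$. When $|z|<\eta$ the term $2\kappa I$ suffices.

Write $|z|_\rho=(\rho^2+|z|^2)^{1/2}$, and let $B_\rho$ be the ball of radius $\rho$ about $0$.

**Lemma 4.** Let $\rho\ge\ell_*$. Suppose $Z_0=z$ and $dZ=b\,dt+d\mathcal N$, where $\mathcal N$ is a continuous martingale with $\mathcal N_0=0$ and $d\langle\mathcal N\rangle=2a(Z)\,dt$.

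(i) The probability that $|\mathcal N|$ reaches $\lambda$ by time $t$, and before $Z$ leaves $B_\rho$, is at most $2d\exp(-c\lambda^2/(t\rho^\xi))$.

(ii) If $|b|\le L|Z|$ and $0<\epsilon\le1$, then
$$\mathbb P\Big(\sup_{s\le t}|Z_s|_\rho>e^{Lt+\epsilon}|z|_\rho\Big)\le2\exp(-c\epsilon^2\rho^\gamma/t).$$

(iii) If $b=0$ and $j\ge2$, then $\mathbb E|Z_t|_\rho^j\le2|z|_\rho^j\exp(Cj^2t/|z|_\rho^\gamma)$.

*Proof.* Part (i) is the exponential martingale inequality, applied to each coordinate.

For (ii), Itô's formula and (2) show that $\log|Z|_\rho$ has drift at most $L+C\rho^{-\gamma}$ and quadratic variation rate at most $C\rho^{-\gamma}$. If $Ct\rho^{-\gamma}\le\epsilon/2$, apply the same inequality. Otherwise the claim is trivial for small $c$.

For (iii), use Gronwall's lemma and
$$\mathcal L|\cdot|_\rho^j\le Cj^2|\cdot|_\rho^{j-\gamma}\le Cj^2|z|_\rho^{-\gamma}\big(|\cdot|_\rho^j+|z|_\rho^j\big).\qquad\square$$

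By (i), the separation of two particles satisfies
$$\mathbb P(|Z_t-z|\ge\lambda)\le2d\exp\Big(-\frac{c\lambda^2}{t(|z|+\lambda+\ell_*)^\xi}\Big).\tag{3}$$
In particular, $\mathbb P(|Z_t|\ge\lambda\rho)\le Ce^{-c\lambda^\gamma}$ whenever $\rho\ge\max(|z|,\ell_*,t^{1/\gamma})$.

### 2.2 The basic martingale

By isotropy, $a(z)z=a_L(|z|)z$ for a scalar function $a_L$. A radial $C^2$ function $f$ therefore satisfies
$$f'(r)=\frac1{a_L(r)r^{d-1}}\int_0^r\mathcal Lf(s)\,s^{d-1}ds.\tag{4}$$
Use this formula to define the radial solution $g$ of $-\mathcal Lg=\chi$ that vanishes at infinity. By (2) and the assumptions on $\chi$,
$$|\nabla g(z)|\le C\min(|z|^{1-\xi},|z|^{-2}),\qquad\|g\|_\infty\le C.$$

Let $\mathcal H$ be the reproducing kernel Hilbert space of $Q$. It consists of the divergence-free fields $u$ with $\|u\|_{\mathcal H}^2=(2\pi)^{-2d}\int|\hat u|^2/\mathcal E<\infty$. Define $\Sigma(x,y)\in\mathcal H$ and $\Sigma[\nu]\in\mathcal H$ by
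$$\langle\Sigma(x,y),u\rangle_{\mathcal H}=\nabla g(x-y)\cdot(u(x)-u(y)),\qquad\Sigma[\nu]=\iint\Sigma(x,y)\,\nu(dx)\nu(dy).$$
Thus $\Sigma[\cdot]$ is an $\mathcal H$-valued quadratic form, and $\|\Sigma[\nu]\|_{\mathcal H}$ is unchanged when $\nu$ is translated. With $z=x-y$,
$$\|\Sigma(x,y)\|_{\mathcal H}^2=2\nabla g(z)\cdot D(z)\nabla g(z)\le C|z|^\gamma.\tag{5}$$

**Lemma 5.** The process $M_t[\nu]=g[\nu_t]+\int_0^t\chi[\nu_s]\,ds$ is a continuous martingale, and
$$M_t[\nu]=\mathbb E\big[V[\nu]\,\big|\,\mathcal F_t\big],\qquad d\langle M[\nu]\rangle_t=\|\Sigma[\nu_t]\|_{\mathcal H}^2\,dt.$$

*Proof.* Apply Itô's formula to $g(X_t-X_t')$ for particles started at $x$ and $y$. Condition on $W$ and integrate against $\nu\otimes\nu$. This gives $dM_t=\langle\Sigma[\nu_t],dW_t\rangle_{\mathcal H}$.

For fixed $\kappa$ the operator $\mathcal L$ is uniformly elliptic, so its heat kernel is $O(t^{-d/2})$ by Nash's bound. Hence $\mathbb Eg[\nu_t]\to0$, and $\mathbb EV[\nu]=g[\nu]$. Applying this identity at time $t$ gives the conditional version. $\square$

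In particular $S_2=2(g(0)-g)$. By (2) and (4),
$$S_2(r)\le Cr^\gamma\ \text{ for all }r,\qquad S_2(r)\ge cr^\gamma\ \text{ in the inertial range}.\tag{6}$$

Suppose $Z_0=0$ and $h=\rho^\gamma$, with $\rho$ in the inertial range. Then
$$h\le\mathbb ES_2(|Z_h|)\le2h,\qquad\mathbb P(|Z_h\cdot e_1|\ge c\rho)\ge c.\tag{7}$$
The first claim follows from $\mathbb ES_2(|Z_h|)=2\int_0^h\mathbb E\chi(Z_s)\,ds$ and (3). The second then follows from (3), (6), the Paley–Zygmund inequality and isotropy.

For $p\ge2$, define a translation-invariant seminorm on measures by $\|\nu\|_{(p)}=\|\langle\theta,\nu\rangle\|_{L^p}$. Its $p$-th power is a constant multiple of $\mathbb EV[\nu]^{p/2}$. Writing $V[\nu]^n$ as a time-ordered integral and conditioning successively gives
$$\mathbb EV[\nu]^n\le n!\,\big(\|g\|_\infty\|\nu\|_{TV}^2\big)^n.$$
So $\|\nu\|_{(p)}\le C_p\|\nu\|_{TV}$. Splitting the integral $V[\nu]$ at time $t$ now yields
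$$\mathbb E\|\nu_t\|_{(p)}^p\le\|\nu\|_{(p)}^p\le C_p\big(t^{p/2}\|\nu\|_{TV}^p+\mathbb E\|\nu_t\|_{TV}^p\big).\tag{8}$$

Finally, a vector of length $s$ is a sum of at most $2+s/r$ vectors of length $r$. So the structure functions of any homogeneous isotropic field satisfy
$$S_p(s)\le(2+s/r)^pS_p(r).\tag{9}$$

### 2.3 Pushes

Let $Y$ be a tagged particle. Let $U\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ be divergence free with $U(0)=0$, and let $\Phi_s$ be its flow. Take $\ell_*\le\ell\le1$ and $A\ge1$.

A *push* $(U,\ell,A)$ is a time interval of length $\tau=\ell^\gamma/A$ during which we add to the velocity the drift $u(x-Y_t)$, where $u=(\ell/\tau)U(\cdot/\ell)$. Precisely, we pass to the measure $\tilde{\mathbb P}=G\,\mathbb P$, where
$$G=\exp\Big(\int\langle u(\cdot-Y_t),dW_t\rangle_{\mathcal H}-\frac\tau2\|u\|_{\mathcal H}^2\Big)$$
is the Girsanov density. Scaling gives $\tau\|u\|_{\mathcal H}^2\le C_UA$. The density of $N$ successive pushes with the same $U$ and $A$ therefore satisfies
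$$\mathbb EG^2\le e^{C_UAN}.\tag{10}$$

Since $G$ depends only on $W$ and $Y$, the conditional laws of the other particles given $(W,Y)$ are unchanged. Under $\tilde{\mathbb P}$, the separation of any two particles satisfies the hypothesis of Lemma 4, with $|b|\le\operatorname{Lip}(U)|Z|/\tau$.

If $Z=X-Y$ and $|Z_0|\le R\ell$ at the start of the push, then
$$\tilde{\mathbb P}\Big(\sup_{s\le1}\big|Z_{s\tau}/\ell-\Phi_s(Z_0/\ell)\big|\ge\delta\Big)\le2d\,e^{-c(U,R,\delta)A}.\tag{11}$$
Indeed, by Gronwall's lemma the deviation is at most $e^{\operatorname{Lip}U}\sup|\mathcal N|/\ell$. Until it reaches $\delta$, the process $Z$ stays in a ball of radius $(R+\|U\|_\infty+\delta)\ell$, so Lemma 4(i) applies.

## 3. Proof of Theorem 1

Let $\mu_t=K_{0,t}(0)$ be the cloud released from one point, and put
$$w(t)=\mathbb E\|\Sigma[\mu_t]\|_{\mathcal H}.$$
The first step expresses the fact that the size of this cloud fluctuates on its own scale.

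**Lemma 6.** Let $T=\ell^\gamma$, with $\ell$ in the inertial range. Then $w(t)\le C\sqrt T$ for $t\le T$, and $\int_0^Tw\ge cT^{3/2}$.

*Proof.* By (3), (5) and Jensen's inequality, $\mathbb E\|\Sigma[\mu_t]\|_{\mathcal H}^4\le CT^2$ for $t\le T$. This gives the upper bound.

Start three particles $X,X',Y$ at $0$, and apply a push $(U,\ell,A)$ with $A\ge2$ during $[T-\tau,T]$. By (3) and (7), there are constants $c_0,R$ such that, with probability at least $c_0$, at time $T-\tau$,
$$|(X-X')\cdot e_1|\ge c_0\ell,\qquad|X-Y|\le R\ell,\qquad|X'-Y|\le R\ell.$$
For large $\lambda$, choose $U$ equal to $(\log\lambda)(z_1,-z_2,0,\dots,0)$ on $B_{\lambda R}$. If $A=A(\lambda)$ is large, (11) gives
$$\tilde{\mathbb P}\big((c_0\lambda-2)\ell\le|X_T-X_T'|\le(2R\lambda+2)\ell\big)\ge c_0/2.$$
By (6), we can fix $\lambda$, and then shrink the inertial range, so that
$$\mathbb E\big[G\,S_2[\mu_T]\big]=\tilde{\mathbb E}\,S_2(|X_T-X_T'|)\ge4T.$$

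Write $M=M[\delta_0]$. Since $M_0-M_T\ge\frac12S_2[\mu_T]-T$, we have $\mathbb E[G(M_0-M_T)]\ge T$. Cauchy–Schwarz and (10) give $\operatorname{Var}M_T\ge cT^2$. By Lemma 5 and Hölder's inequality,
$$cT^2\le\int_0^T\mathbb E\|\Sigma[\mu_t]\|_{\mathcal H}^2\,dt\le\Big(\int_0^Tw\Big)^{2/3}(CT^3)^{1/3}.\qquad\square$$

Fix $r$ in the inertial range and put $h=r^\gamma$. Let $Z^*$ be independent of everything else, with the law of the separation at time $h$ of two particles started together. Put
$$\nu^*=\delta_{Z^*}-\delta_0,\qquad w^*(t)=\mathbb E\|\Sigma[\nu_t^*]\|_{\mathcal H}.$$

**From clouds to increments.** Let $\pi_x=K_{h,h+t}(x)$, so that $\mu_{t+h}=\int\pi_x\,\mu_h(dx)$. Because $\Sigma$ is quadratic,
$$\Sigma[\mu_{t+h}]=\int\Sigma[\pi_x]\,\mu_h(dx)-\frac12\iint\Sigma[\pi_x-\pi_y]\,\mu_h(dx)\mu_h(dy).$$
The kernels $\pi_x$ are independent of $\mu_h$. Taking norms and expectations, and using translation invariance, we obtain
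$$w(t+h)\le w(t)+\tfrac12w^*(t).\tag{12}$$

**Summing over scales.** Put $w_j=h^{-1}\int_{jh}^{(j+1)h}w$. By (12), for integers $i<j$,
$$w_j-w_i\le\frac1{2h}\int_{ih}^{jh}w^*.$$
Let $L$ be a large fixed integer. Let $n=L^k$ with $k\ge1$, and suppose $(nh)^{1/\gamma}$ lies in the range of Lemma 6. That lemma gives some $j<n$ with $w_j\ge c\sqrt{nh}$. It also gives, for every $i\le n/L$,
$$w_i\le C\sqrt{2nh/L}\le\tfrac c2\sqrt{nh}.$$
Hence $j>n/L$ and $\int_{nh/L}^{nh}w^*\ge ch\sqrt{nh}$. By Cauchy–Schwarz, $\int_{nh/L}^{nh}(w^*)^2\ge c^2h^2$. These intervals are disjoint for different $k$, so
$$\int_0^1w^*(t)^2\,dt\ge ch^2\log(1/r).\tag{13}$$

**Entropy.** Let $m=\mathbb ES_2(|Z^*|)$, which lies in $[h,2h]$ by (7). The process $\bar M_t=M_t[\nu^*]/m$ is a nonnegative martingale with mean one, bounded on $[0,1]$. For $\epsilon>0$, Cauchy–Schwarz gives
$$\mathbb E\frac{\|\Sigma[\nu_t^*]\|_{\mathcal H}^2}{\bar M_t+\epsilon}\ge\frac{w^*(t)^2}{1+\epsilon}.$$
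Apply Itô's formula to $(\bar M+\epsilon)\log(\bar M+\epsilon)$ and let $\epsilon\to0$. Since $\mathbb E[\bar M_0\log\bar M_0]\ge0$, (13) gives a constant $\beta>0$ with
$$\mathbb E[\bar M_1\log\bar M_1]\ge\frac1{2m^2}\int_0^1(w^*)^2\ge2\beta\log(1/r).$$
Jensen's inequality under the probability measure $\bar M_1\,\mathbb P$ now gives
$$\mathbb E\bar M_1^{p/2}\ge\exp\big((\tfrac p2-1)\,\mathbb E[\bar M_1\log\bar M_1]\big)\ge r^{-\beta(p-2)}.$$

On the other hand, $m\bar M_1$ is a conditional expectation of $|\theta(Z^*)-\theta(0)|^2$. By (9) and (3),
$$m^{p/2}\,\mathbb E\bar M_1^{p/2}\le\mathbb ES_p(|Z^*|)\le C_pS_p(r).$$
Since $m\ge r^\gamma\ge cS_2(r)$, Theorem 1 follows. $\square$

## 4. Fronts: the lower bounds in Theorem 2

Fix a field $U$ as in §2.3 that equals $\pm e_1$ within distance $1/2$ of the segment $\pm[e_1,2e_1]$. For example, take $U=(\partial_2\phi,-\partial_1\phi,0,\dots,0)$, where $\phi\in C_c^\infty$ equals $\pm z_2$ on those sets and vanishes near $0$.

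A push $(U,\ell,A)$ doubles the distance between two clouds located near $Y\pm\ell e_1$. We first bound the mass that leaks out of them.

**Lemma 7.** For $\delta\in(0,1)$ there are $A_\delta$ and $c_\delta>0$ with the following property. Consider a push $(U,\ell,A)$ on $[0,\tau]$ with $A\ge A_\delta$, and put
$$L_n=n+\log A,\qquad\rho_n=\ell\Big(\frac{L_n^6}{2^nA}\Big)^{1/\gamma}.$$
Let $m\ge0$ be an integer such that
$$\rho_m\ge\ell_*,\qquad\sum_{n\le m}2^n\rho_n\le c_\delta\ell.\tag{14}$$
Then there is an event $E$, determined by $Y$ and some auxiliary particles, with $\tilde{\mathbb P}(E)\ge1/2$ and the following property. For any further particle $X$, if $Z=X-Y$ and $|Z_0|\le2\ell$, then
$$\tilde{\mathbb P}\big(|Z_\tau/\ell-\Phi_1(Z_0/\ell)|>\delta\ \big|\ E\big)\le\varepsilon:=\begin{cases}\exp(-L_m^2),&\xi>1,\\ \exp(-2^m),&\xi\le1.\end{cases}$$

*Proof.* For large $A$ the sequence $\rho_n$ decreases. The *intervals of level $n$* are the $2^n$ dyadic subintervals of $[0,\tau]$. Their length $t_n$ satisfies $\rho_n^\gamma/t_n=L_n^6$.

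Put $R=3+\|U\|_\infty$. At the start $s$ of each interval $I$ of level $n\le m$, release auxiliary particles from a fixed $\rho_n$-net of $\overline B_{R\ell}$, translated by $Y_s$. Call them the *markers of $I$*. There are at most $e^{CL_n}$ of them.

Put $\lambda_n=\exp(2^{-n}\operatorname{Lip}U+(n+1)^{-2})$, so that $\prod_n\lambda_n\le C$. Let $E$ be the event that both of the following hold.

- For every interval $I$ of level $n<m$ and each half $J$ of $I$, the distance between any marker of $I$ and any marker of $J$ is at most $\lambda_n(y+\rho_n)$ throughout $J$. Here $y$ is their distance at the start of $J$.
- Every marker of $[0,\tau]$ follows $\Phi$ to within $\delta/2$, in the sense of (11).

Use Lemma 4(ii) with $\epsilon=(n+1)^{-2}\ge L_n^{-2}$, together with (11). For large $A$ this gives
$$\tilde{\mathbb P}(E^c)\le\sum_ne^{CL_n-cL_n^2}+A^Ce^{-c(\delta)A}\le\tfrac12.$$

Let $\sigma$ be the exit time of $Z$ from $B_{R\ell}$. If $I$ starts at a time $s\le\sigma$, let $P^I$ be the marker of $I$ nearest to $X_s$, and put
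$$\Delta_I=\sup\{|X_t-P_t^I|:\ t\in I,\ t\le\sigma\}.$$
Otherwise put $\Delta_I=0$.

Let $I$ have level $n<m$ and halves $I',I''$. We argue on $E$ and up to time $\sigma$. The markers $P^I$ and $P^{I'}$ start within $2\rho_n$ of each other, so they stay within $3\lambda_n\rho_n$ on $I'$. At the midpoint, $P^I$ and $P^{I''}$ are therefore within $3\lambda_n\rho_n+\Delta_{I'}+\rho_n$. Using $E$ again on $I''$ gives
$$\Delta_I\le\lambda_n^2\,(5\rho_n+\Delta_{I'}+\Delta_{I''}).$$
Iterating,
$$\Delta_{[0,\tau]}\le C\sum_{n<m}2^n\rho_n+C\sum_{I\text{ of level }m}\Delta_I.\tag{15}$$

Now let $I$ have level $m$. For $y\ge1$, Lemma 4(ii) with $\rho=y\rho_m$ and $\epsilon=1$ gives
$$\tilde{\mathbb P}(\Delta_I>Cy\rho_m\mid\text{the past at the start of }I)\le2\exp(-cy^\gamma L_m^6).$$
It follows that the last sum in (15) is at most $C2^m\rho_m$ outside an event of probability $\varepsilon/2$. For $\xi>1$, use a union bound with $y=1$. For $\xi\le1$ we have $\gamma\ge1$, so the conditional expectation of $e^{\Delta_I/\rho_m}$ is at most $C$. Then apply Markov's inequality to $\exp(\sum_I\Delta_I/\rho_m)$.

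On $E$ and outside this event, (14) and (15) show that, for $s\tau\le\min(\sigma,\tau)$,
$$|Z_{s\tau}/\ell-\Phi_s(Z_0/\ell)|\le\delta/2+Cc_\delta\le\delta.$$
This forces $\sigma>\tau$ and proves the lemma. $\square$

The leaked mass could eventually cancel the two clouds. The next lemma avoids this by allowing us to restart from clean data.

Fix a radial Schwartz probability density $\psi$ whose Fourier transform has compact support, and write $\psi_s=s^{-d}\psi(\cdot/s)$. For a small constant $\alpha$, put
$$\nu^r=\psi_{\alpha r}*(\delta_{re_1}-\delta_{-re_1}),\qquad s_p(r)=\|\nu^r\|_{(p)}.$$
Minkowski's inequality and (6) give, in the inertial range and for small $\alpha$,
$$S_p(2r)^{1/p}\ge s_p(r)\ge s_2(r)\ge S_2(2r)^{1/2}-C(\alpha r)^{\gamma/2}\ge cr^{\gamma/2}.\tag{16}$$

**Lemma 8.** If $\alpha$ is small enough, the following holds. Let $\ell_k=2^kr$, with $\ell_N\le1$ and $2^{-N}\le\alpha^2$. Suppose that Lemma 7 applies to the pushes $(U,\ell_k,A)$, $k<N$, with $\delta=\alpha^2$ and a common large $A$. Suppose also that their errors satisfy $\sum_k\varepsilon_k\le\alpha^4$. Then, for all $p\ge2$,
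$$s_p(\ell_N)^p\le2^pe^{CAN}s_p(r)^p.$$

*Proof.* Start $Y$ at $0$ and perform the pushes in succession, ending at time $T$. Let $\hat{\mathbb P}=\hat G\,\mathbb P$ be $\tilde{\mathbb P}$ conditioned on all the events $E_k$ from Lemma 7.

By translation invariance, each $E_k$ is independent of the past under $\tilde{\mathbb P}$. Hence $\hat G\le2^NG$ and $\mathbb E\hat G^2\le e^{CAN}$. Moreover, for a further particle $X$, the values $z_k$ of $X-Y$ after $k$ pushes form a Markov chain under $\hat{\mathbb P}$. Its transitions are those estimated in Lemma 7.

Let $\pi^\pm$ be the law of $z_N$ when $z_0$ has density $\psi_{\alpha r}(\cdot\mp re_1)$. Since $\hat G$ does not involve the Brownian motion of $X$,
$$\pi^+-\pi^-=\mathbb E\big[\hat G\,\nu_T^r(\cdot+Y_T)\big].$$
Interpolation between $L^1$ and $L^2$ gives $\|\hat G\|_{L^{p/(p-1)}}\le e^{CAN/p}$. By Minkowski's and Hölder's inequalities and (8),
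$$\|\pi^+-\pi^-\|_{(p)}\le e^{CAN/p}s_p(r).\tag{17}$$

We next locate $\pi^\pm$. Outside an event of $\hat{\mathbb P}$-probability $C\alpha^4$, we have $|z_0\mp re_1|\le r/8$ and, inductively,
$$|z_k\mp\ell_ke_1|\le r/8+\alpha^2\ell_k\le\ell_k/4.$$
To control the exceptional event we bound second moments. During push $k$ the drift moves $X-Y$ by at most $C\ell_k$. By (2), the martingale part has conditional second moment at most $CA^{-1}(|z_k|+\ell_k)^2$, and conditioning on $E_k$ at most doubles this. So in $L^2(\hat{\mathbb P})$ we have $\|z_{k+1}\|\le\frac32\|z_k\|+C\ell_k$, and hence $\|z_N\|\le C\ell_N$. With $\ell=\ell_N$, Cauchy–Schwarz gives
$$\int|z\mp\ell e_1|\,\pi^\pm(dz)\le C\alpha^2\ell,\tag{18}$$
where $C$ is independent of $\alpha$.

Let $\bar\theta=\psi_{\alpha\ell}*\theta$, and choose a Schwartz function $\Psi$ with $\Psi*\psi=\psi$. Then
$$\nabla\bar\theta(0)=\int\big(\bar\theta(-x)-\bar\theta(0)\big)\nabla\Psi_{\alpha\ell}(x)\,dx.$$
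Applying (9) to $\bar\theta$ gives $\|\nabla\bar\theta(0)\|_{L^p}\le Cs_p(\ell)/(\alpha\ell)$, with $C$ independent of $p$ and $\alpha$. By Minkowski's inequality and (18),
$$\|\pi^+-\pi^-\|_{(p)}\ge\|\langle\bar\theta,\pi^+-\pi^-\rangle\|_{L^p}\ge(1-C\alpha)s_p(\ell)\ge\tfrac12s_p(\ell).$$
Together with (17), this proves the lemma. $\square$

Fix such an $\alpha$. Let $\ell_0$ be the upper end of the range in which (16) holds.

**Proof of Theorem 2(a).** Here $\gamma<1$, so
$$\sum_{n\ge0}2^n\rho_n\le C\ell\,\big((\log A)^6/A\big)^{1/\gamma}.$$
Fix $A$ large. The second condition in (14) then holds for every $m$.

For each $\ell=\ell_k$, take the largest $m$ with $\rho_m\ge\ell_*$. It exists when $r$ is in the inertial range. Since $\rho_{m+1}<\ell_*$,
$$\ell_k/\ell_*\le e^{(L_m+1)/\gamma}\le e^{L_m^2}.$$
Thus $\sum_k\varepsilon_k\le2\ell_*/r\le\alpha^4$. Choose $N$ with $\ell_N\in(\ell_0/2,\ell_0]$. Lemma 8 and (16) give
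$$S_p(2r)\ge c^pe^{-CAN}\ge c^pr^{C'}.\qquad\square$$

**Proof of the lower bounds in Theorem 2(b) and (c).** Let $N=\lceil p\rceil$. Let $m$ be the least integer with $\exp(-2^m)\le\alpha^4/N$, so that $2^m\asymp\log p$. Put $A=C_12^{(1-\xi)m}m^7$. For large $p$ we have $L_m\le3m$, and
$$2^n\rho_n/\ell=\big(2^{(1-\xi)n}L_n^6/A\big)^{1/\gamma}.$$
These terms are dominated by a geometric series if $\xi<1$. If $\xi=1$, each is at most $C/(C_1m)$. So (14) holds in the inertial range when $C_1$ is a large constant.

Lemma 8 and $2^p\le e^{AN}$ give $s_p(r)^p\ge e^{-CAN}s_p(2^Nr)^p$. Iterate until the scale lies in $(2^{-N}\ell_0,\ell_0]$, and apply (16). This gives $S_p(2r)\ge c_pr^{CA}$, where $A\le C(\log p)^{1-\xi}(\log\log p)^7$. $\square$

## 5. Steering: the upper bounds in Theorem 2

In this section $\xi\le1$, so $\gamma\ge1$. The *overlap* of two probability measures $\mu,\mu'$ is the mass of $\mu\wedge\mu'$, which equals $1-\frac12\|\mu-\mu'\|_{TV}$. By (8), it suffices to show that two nearby clouds overlap almost completely, except with very small probability.

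We will build processes from successive *moves*. The duration of a move is decided before it starts, and its endpoint is sampled using auxiliary randomness. An ordinary particle is called *free*.

Fix $W$. Suppose that a process starts at $x_0$, makes at most $n$ moves, and then runs freely until a fixed time $t$. Suppose that each move, from $(s,x)$ to time $s'$, has law at most $\Lambda K_{s,s'}(x)$. By Chapman–Kolmogorov,
$$\text{its law at time }t\text{, given }W\text{, is at most }\Lambda^nK_{0,t}(x_0).\tag{19}$$

### 5.1 Very close clouds

**Lemma 9.** There is $R_1\ge1$ such that, if $\ell_*\le\rho\le1$, $t=\rho^\gamma$ and $|x-y|\le\rho/R_1$, then the expected overlap of $K_{0,t}(x)$ and $K_{0,t}(y)$ is at least $1/2$.

*Proof.* Put $q=2d/(d-\gamma)$. The Caffarelli–Kohn–Nirenberg inequality [3] states that $\|f\|_q^2\le C\int|z|^\xi|\nabla f|^2$ for $f\in C_c^\infty(\mathbb R^d)$. Use it near the origin, and the usual Sobolev inequality elsewhere. By (2),
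$$\|f\|_q^2\le C\int(\nabla f\cdot a\nabla f+f^2).$$
By Varopoulos's theorem [7, §2.4], this implies $\|e^{t\mathcal L}\|_{L^2\to L^\infty}\le Ct^{-d/(2\gamma)}$ for $t\le1$. By duality and the spectral theorem, the heat kernel $\mathsf p_t$ of $\mathcal L$ satisfies
$$\mathsf p_t\le C\rho^{-d},\qquad|\partial_t\mathsf p_t|\le C\rho^{-d-\gamma}.$$

For fixed $\kappa$ and $\eta$, the kernel $\mathsf p_t$ is continuous. Mollifying the measures $K_{0,t}(x)$ therefore shows that they have $L^2$ densities $k^x$, with $\mathbb E\int k^xk^y=\mathsf p_t(x-y,0)$. Apply (4) to the radial function $\mathsf p_t(\cdot,0)$ to get
$$\mathbb E\|k^x-k^y\|_2^2\le C\rho^{-d-\gamma}|x-y|^\gamma\le C\rho^{-d}R_1^{-\gamma}.$$

Consider the ball of radius $R\rho$ about the position of another particle started at $x$. Use Cauchy–Schwarz inside this ball and (3) outside it:
$$\mathbb E\|k^x-k^y\|_1\le C(R^dR_1^{-\gamma})^{1/2}+Ce^{-cR^\gamma}.$$
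Choose $R$ and then $R_1$ so that the right side is at most 1. $\square$

### 5.2 Steered particles

Call $(v,\Lambda)$ *attainable* if the following holds for all $\rho$ in the inertial range, with $h=\rho^\gamma$. There is a random probability measure $\pi$, determined by $W|_{[0,h]}$, such that
$$\pi\le\Lambda K_{0,h}(0),\qquad\mathbb E\int x\,\pi(dx)=v\rho\,e_1.$$
It suffices that the first component of the mean be at least $v\rho$. Indeed, we can average the rule with its conjugate under $(x_1,x')\mapsto(x_1,-x')$, and then mix it with $K_{0,h}(0)$. By symmetry, such a rule exists from any point and in any unit direction $e$.

In a *steered step*, a particle moves freely for time $h$. It then jumps to a point sampled, conditionally independently given $W$, from the measure $\pi$ attached to its starting position. Given the past before the step, the jump has mean $v\rho e$, and by (3),
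$$\mathbb P(|\text{jump}|\ge\lambda\rho)\le C\Lambda e^{-c\lambda}.\tag{20}$$

**Lemma 10.** Some pair $(v_1,2)$ with $0<v_1\le1$ is attainable. If $\xi=1$, then every $v$ is attainable with some $\Lambda=\Lambda(v)$.

*Proof.* For the first claim, run two particles and keep the one with the larger first coordinate. Its conditional law is at most $2K_{0,h}(0)$. Its mean first coordinate is $\frac12\mathbb E|Z_h\cdot e_1|\ge c\rho$, by (7).

Now let $\xi=1$, so that $h=\rho$. Suppose that $(v,\Lambda)$ is attainable, with $v\ge v_1$. We increase $v$ by a fixed amount.

Let $u\le v_1$ be a small positive constant and $n$ a large integer, and put $t=nh$. Start two particles at $0$. Steer them for $n$ steps, conditionally independently given $W$, in the two directions
$$\big(\sqrt{v^2-u^2}\,e_1\pm ue_2\big)/v.$$
Keep the one with the larger final first coordinate. By (19), its conditional law is at most $2\Lambda^nK_{0,t}(0)$. If $Z$ denotes the separation, its mean first coordinate is at least
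$$(v-u^2/v_1)\,t+\tfrac12\mathbb E|Z_t\cdot e_1|.\tag{21}$$

Decompose
$$Z_s=\mathcal N_s+2uh\lfloor s/h\rfloor e_2+\mathcal R_{\lfloor s/h\rfloor}.$$
Here $\mathcal N$ collects the free increments, so $d\langle\mathcal N\rangle=2a(Z)\,ds$. The process $\mathcal R$ is the discrete martingale of centered jumps. By (20) and Burkholder's inequality, $\|\mathcal R_k\|_{L^4}\le C_\Lambda t/\sqrt n$, which is at most $t$ for large $n$.

Let $y=\sup_{s\le t}\|Z_s\|_{L^4}$. The Burkholder–Davis–Gundy inequality and (2) give $\|\mathcal N_s\|_{L^4}^2\le Ct(y+t)$ for $s\le t$. Hence $y\le Ct$ and $\|\mathcal N_t\|_{L^4}\le Ct$, with $C$ independent of $u$, $v$ and $\Lambda$.

For $t\le cu$, we also have
$$\mathbb E(\mathcal N_t\cdot e_1)^2\ge c\int_0^t\mathbb E\min(|Z_s|,1)\,ds\ge c\int_0^t\big(|\mathbb EZ_s|-\mathbb E|Z_s|^2\big)ds\ge c'ut^2.$$
Hölder's inequality then gives $\mathbb E|\mathcal N_t\cdot e_1|\ge cu^{3/2}t$. So (21) is at least
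$$\big(v-u^2/v_1+cu^{3/2}-C_\Lambda/\sqrt n\big)\,t.$$
Fix $u$ small, independently of $v$ and $\Lambda$, and then take $n$ large. This shows that $(v+u^2,2\Lambda^n)$ is attainable. Iterating proves the lemma. $\square$

**Lemma 11.** For each large $A$ there is $\delta(A)\in(0,\frac12]$ with the following property. Let $\ell$ be in the inertial range, which may depend on $A$. Let $|x-y|\le\ell$ and $\tau=5\ell^\gamma/A$. Then $K_{0,\tau}(x)$ and $K_{0,\tau}(y)$ have overlap at least $\delta(A)$ with probability at least $1-e^{-cA}$. If $\xi<1$, one can take $\delta(A)=\exp(-CA^{1/(1-\xi)})$.

*Proof.* Choose an attainable pair $(v,\Lambda)$ and a number $H$ such that $A=vH^{1-\xi}$. If $\xi<1$, take $(v_1,2)$, which determines $H$. If $\xi=1$, take $v=A$ and let $H$ be large depending on $A$. In both cases $H$ is as large as we wish compared with $v$ and $\Lambda$.

Put $\rho=\ell/H$. Measure lengths in units of $\rho$ and times in units of $\rho^\gamma$, so that $\tau=5H/v$. Let $R_0=R_0(v,\Lambda)$ be large. Start $X$ at $x$ and $X'$ at $y$, and let $z_k$ be $X-X'$ after $k$ moves. The moves are as follows.

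- If $|z_k|>R_0$, then $X$ makes a steered step in the direction $-z_k/|z_k|$, and $X'$ moves freely.
- If $|z_k|\le R_0$, we make an *attempt*. We advance time by $(R_0R_1)^\gamma$ and sample the endpoints from a maximal coupling of the two kernels. By Lemma 9, the particles merge with conditional probability at least $1/2$.

We stop when the particles merge, or when $|z_k|>2H$, or after $\lceil A\rceil$ attempts, or after $n=\lceil4H/v\rceil$ moves. Since $A/H=vH^{-\xi}$ is small, the total time is at most $\tau$. The probability of $\lceil A\rceil$ failed attempts is at most $2^{-A}$.

Let $\Delta=z_{k+1}-z_k$. In a steered move, $\Delta$ has conditional mean $-vz_k/|z_k|$. By (3) and (20), its conditional second moment is at most $C|z_k|^\xi+C\Lambda$. Since
$$|z+\Delta|\le|z|+\frac{z\cdot\Delta}{|z|}+\frac{|\Delta|^2}{2|z|},$$
the conditional mean of $|z_{k+1}|-|z_k|$ is at most
$$-v+C|z_k|^{\xi-1}+C\Lambda/|z_k|\le-v/2.$$
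The last inequality holds for large $R_0$. When $\xi=1$, it also uses that $v=A$ is large.

In an attempt, compare both endpoints with that of a free particle started at $X$. By (3), $|\Delta|$ has exponential tails at scale $R_0R_1$. Its mean is therefore at most some $C_1=C_1(v,\Lambda)$.

For large $H$, both kinds of move satisfy, conditionally on the past,
$$\mathbb P(|\Delta|\ge\lambda H^{\xi/2})\le Ce^{-c\lambda},$$
with constants independent of $v$ and $\Lambda$. This follows from (3), (20) and $|z_k|\le2H$. By Bernstein's maximal inequality, the martingale part of $|z_k|$ reaches $H/2$ with probability at most
$$\exp\big(-c\min(H^{2-\xi}/n,\ H^{1-\xi/2})\big)\le e^{-c'A}.$$
If it does not, then up to the stopping time,
$$|z_k|\le\tfrac32H-\tfrac12vk+(\tfrac12v+C_1)\lceil A\rceil<2H-\tfrac12vk.$$
This excludes both $|z_k|>2H$ and $k=n$. So the particles merge with probability at least $1-2^{-A}-e^{-c'A}$.

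After stopping, let the particles run freely until time $\tau$, together if they have merged. By (19), the overlap in question is at least $\Lambda^{-n}\,\mathbb P(\text{merge}\mid W)$. By Markov's inequality, this is at least $\frac12\Lambda^{-n}$ with probability at least $1-e^{-cA}$. For $\xi<1$ we have $\Lambda=2$ and $n\le CA^{1/(1-\xi)}$. $\square$

### 5.3 Proof of the upper bounds in Theorem 2(b) and (c)

Fix a large $A$ and write $\delta=\delta(A)$. Let $|x-y|=r$, with $r$ in the inertial range, and let $\nu=\delta_x-\delta_y$. Put $N=\lfloor c_1\log(1/r)\rfloor$, where $c_1$ is a small constant independent of $A$.

We couple particles from $x$ and $y$ in at most $2N$ rounds. At the start of a round let $Z$ be their separation, and put $\ell=|Z|_r$. If $\ell>\sqrt r$, we stop and say that the pair has *escaped*. Otherwise the round lasts $5\ell^\gamma/A$. All rounds end before $t=r^{\gamma/4}$.

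Let $\mu,\mu'$ be the two transition laws of a round, given $W$. Call the round *good* if their overlap is at least $\delta$, and *bad* otherwise.

- In a bad round, sample the endpoints independently from $\mu$ and $\mu'$.
- In a good round, let $\pi$ be the multiple of $\mu\wedge\mu'$ with mass $\delta$. With probability $\delta$, merge the particles at a point with law $\pi/\delta$. Otherwise sample them independently from $(\mu-\pi)/(1-\delta)$ and $(\mu'-\pi)/(1-\delta)$.

Afterwards the particles run freely until time $t$, together if they have merged. Given $W$, this is a coupling of $K_{0,t}(x)$ and $K_{0,t}(y)$.

Given $W$, the probability of surviving $N$ good rounds without merging is at most $(1-\delta)^N$. In a good round, the part of the transition law in which we do not merge is
$$\frac{(\mu-\pi)\otimes(\mu'-\pi)}{1-\delta}\le2\,\mu\otimes\mu'.$$
Let $\mathcal B$ be the event that two *free* particles, observed in rounds defined by the same rule, have fewer than $N$ good rounds. Then
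$$\tfrac12\|\nu_t\|_{TV}\le(1-\delta)^N+\min\big(1,\,2^N\mathbb P(\mathcal B\mid W)\big),$$
and therefore
$$\mathbb E\|\nu_t\|_{TV}^p\le4^p\big(e^{-p\delta N}+2^N\mathbb P(\mathcal B)\big).\tag{22}$$

On $\mathcal B$, the free pair either has at least $N$ bad rounds or escapes. By Lemma 11 and the strong Markov property, the first alternative has probability at most $4^Ne^{-cAN}$.

For the second alternative, apply Lemma 4(iii) with $j=A$ and $\rho=r$. Each round multiplies the expectation of $|Z|_r^A$ by at most $e^{CA}$. By Markov's inequality, the probability of escape is at most
$$e^{2CAN}(2r)^{A/2}\le e^{-AN},$$
provided $c_1$ is small. Hence $2^N\mathbb P(\mathcal B)\le e^{-c'AN}$ for large $A$.

If $p\ge A/\delta(A)$, then (8) and (22) give
$$S_p(r)\le C_p\big(r^{p\gamma/8}+e^{-AN}+e^{-c'AN}\big)\le C_p\,r^{cA}.$$
For $\xi<1$, Lemma 11 allows $A=c(\log p)^{1-\xi}$. For $\xi=1$, it allows $A=A(p)$ tending to infinity sufficiently slowly. This completes the proof of Theorem 2. $\square$
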